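# The integral Hasse principle for generalized Fermat equations of arbitrary signature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hasse principle for primitive solutions of $Ax^p+By^q+Cz^r=0$ fails in every signature $(p,q,r)\neq(2,2,2)$. Moreover, every locally soluble equation is congruent to a counterexample modulo any given integer. For pairwise coprime exponents, we place each locally soluble equation in an explicit family whose members are almost all counterexamples. All results are unconditional.

## 1. Introduction

By Legendre's theorem, $Ax^2+By^2+Cz^2=0$ has a nonzero integer solution whenever it has a nonzero solution over every completion of $\mathbb Q$. This article determines the exponents for which such a statement holds. Fix integers $p,q,r\ge2$, called the *signature*. For nonzero integers $A,B,C$, consider the *generalized Fermat equation*
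$$Ax^p+By^q+Cz^r=0.\tag{1.1}$$
A solution in $\mathbb Z$ or $\mathbb Z_\ell$ is *primitive* if $x,y,z$ generate the unit ideal. We allow $xyz=0$.

**Definition 1.1.** The triple $(A,B,C)$ is *locally soluble* if (1.1) has a nonzero real solution and a primitive solution in $\mathbb Z_\ell$ for every prime $\ell$. It is a *counterexample* to the integral Hasse principle if it is locally soluble and (1.1) has no primitive integer solution.

Counterexamples are known in a number of signatures, beginning with those of Lind and Reichardt for $(2,4,4)$ and Selmer for $(3,3,3)$. Darmon and Granville [DG, §8] found class group obstructions, for instance for $x^2+29y^2=3z^3$, and asked what happens in signature $(2,3,5)$. Dahmen [Dah] answered their question by using an algorithm to find counterexamples with pairwise coprime coefficients.

For $p=q=r$ an odd prime, it is conjectured that there are infinitely many counterexamples. Kraus [Kra] proved this for $p\le19$. Assuming the $abc$ conjecture, Dietmann and Marmon [DM] showed that almost all locally soluble equations with $p=q=r\ge6$ are counterexamples.

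Our main result treats all signatures, and shows that counterexamples are profinitely dense among locally soluble triples.

**Theorem A.** *Suppose $(p,q,r)\ne(2,2,2)$. Let $(A,B,C)$ be locally soluble and let $M\ge1$. There are infinitely many triples $(a,b,c)$ of pairwise coprime positive integers, prime to $ABC$ and congruent to $1$ modulo $M$, such that $(Aa,Bb,Cc)$ is a counterexample.*

Thus neither coprimality nor congruence conditions on the coefficients restore the Hasse principle.

**Theorem B.** *For a signature $(p,q,r)$, the following are equivalent.*

1. *There is no counterexample.*
2. *There is no counterexample with pairwise coprime coefficients.*
3. *Some residue class of triples, to some modulus, contains a locally soluble triple but no counterexample.*
4. *$(p,q,r)=(2,2,2)$.*

The case $p=q=r$ includes the conjecture studied by Kraus; see Remark 5.3.

### 1.1. Approach via descent

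Order the exponents so that $p\le q\le r$, and suppose first that $p<r$. For suitable primes $\ell$, replacing $A$ by $A\ell^p$ amounts to requiring $\ell\mid x$ in the original equation. Descent divides the primitive solutions of that equation into finitely many classes. We first insert a new prime into each coefficient, which forces ramification in the fields attached to these classes. The Chebotarev density theorem then supplies, for each class, primes that never divide $x$. Combining descent with Chebotarev's theorem in this way is in the spirit of Minchev's work on strong approximation [Min].

When $p=q=r$, multiplying a coefficient by a $p$th power has no effect. In that case we use the class group of a pure field with many totally ramified primes. This group is large by the argument of Roquette and Zassenhaus [RZ], and the conditions needed for local solubility see only a small quotient of it.

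### 1.2. Statistics

Keyes and Kobin [KK] show that locally soluble triples have positive density exactly when $p,q,r$ are pairwise coprime. For such a signature, with $p<q<r$, fix a triple $(A,B,C)$. Let $\mathcal F(T)$ be the set of triples
$$(Aa^p,\,Bb^q,\,Cc^r)\in[-T,T]^3$$
where $a,b,c\ge1$, the product $abc$ is squarefree and prime to $ABC$, and $c=1$ if $r>pq$. Its size has order $T^{1/p+1/q+1/r}$ if $r<pq$, and $T^{1/p+1/q}$ otherwise.

**Theorem C.** *Let $p<q<r$ be pairwise coprime and let $(A,B,C)$ be locally soluble. Every member of $\mathcal F(T)$ is locally soluble. The proportion having a primitive integer solution is $O((\log T)^{-9/16})$ in signature $(2,3,5)$, and $O(T^{-1/q})$ in all other signatures.*

In particular, signature $(2,3,5)$ has $\gg T^{31/30}$ counterexamples with coefficients bounded by $T$. These families have density zero among all triples, so they do not determine the density of soluble equations. Our method for $p<r$ also does not produce squarefree coefficients.

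### 1.3. Structure of the paper

Section 2 collects the results we use. Section 3 explains how to change the coefficients while preserving local solubility. Section 4 carries out the descent for $p<r$. Section 5 treats equal exponents and proves Theorems A and B. Theorem C is proved in Section 6.

## 2. Preliminaries

### 2.1. Generalized Fermat equations

From now on, $p\le q\le r$. The signature is *hyperbolic* if $1/p+1/q+1/r<1$. The other signatures are
$$(2,2,r),\qquad (2,3,r)\ \text{ with } 3\le r\le6,\qquad (2,4,4),\qquad (3,3,3).\tag{2.1}$$

**Theorem 2.1** ([DG, Theorem 2]). *In hyperbolic signature, (1.1) has only finitely many primitive integer solutions.*

We also use Weil's estimate [Wei]. If $\ell\nmid ABC$, the number $N_\ell$ of solutions of (1.1) in $\mathbb F_\ell^3$ satisfies
$$|N_\ell-\ell^2|\le(p-1)(q-1)(r-1)(\ell-1)\sqrt\ell.\tag{2.2}$$

### 2.2. Preliminaries from algebraic number theory

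Besides class field theory and Chebotarev's theorem, we need four standard facts.

- **(F1)** Only finitely many number fields of bounded degree are unramified outside a given finite set of primes.
- **(F2)** Let $K$ be a number field and $S$ a finite set of its primes. Only finitely many classes in $K^\times/K^{\times r}$ have valuation divisible by $r$ at every prime outside $S$.
- **(F3)** Let $k$ be prime. A subgroup of $\mathrm{GL}_2(\mathbb F_k)$ of order divisible by $k$ either contains $\mathrm{SL}_2(\mathbb F_k)$ or lies in a Borel subgroup [Ser1, Proposition 15].
- **(F4)** Let $\mathcal P$ be a set of primes of density $\delta$, defined up to finitely many exceptions by Frobenius conditions in a finite Galois extension. Then $O(X/(\log X)^\delta)$ positive integers up to $X$ have no prime factor in $\mathcal P$ [Ser2, §2].

### 2.3. Frey curves

Consider signature $(2,3,r)$, and let $k$ be a prime dividing $r$. To a primitive solution with $z\ne0$ we attach the usual Frey curve (cf. [DG], [PSS])
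$$E:\ Y^2=X^3+3ABy\,X+2A^2Bx,$$
which has
$$c_4=-144ABy,\qquad \Delta=1728A^3B^2Cz^r.$$
Let $\rho$ be the Galois representation on $E[k]$, and put $t_\ell=\operatorname{tr}\rho(\mathrm{Frob}_\ell)\in\mathbb F_k$.

**Lemma 2.2.** *For fixed $A,B,C,r$, only finitely many isomorphism classes of $\rho$ occur. If $\ell\nmid6kABC$, then $\rho$ is unramified at $\ell$ and the following hold.*

- *(a) If $\ell\mid x$ and $\ell\equiv3\pmod4$, then $t_\ell=0$.*
- *(b) If $\ell\mid x$ and $\ell\equiv1\pmod4$, then $t_\ell=2u$ for some integers $u,v$ with $u^2+v^2=\ell$.*
- *(c) If $\ell\mid y$ and $\ell\equiv2\pmod3$, then $t_\ell=0$.*
- *(d) If $\ell\mid z$, then $t_\ell=\pm(1+\ell)$.*

*Proof.* Such a prime $\ell$ divides at most one of $x,y,z$. If $\ell\nmid z$, then $E$ has good reduction at $\ell$. If $\ell\mid z$, the reduction is multiplicative and $k\mid v_\ell(\Delta)$. The theory of the Tate curve [Sil, Chapter V] then shows that $\rho$ is unramified at $\ell$ and gives (d). Finiteness follows from (F1).

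If $\ell\mid x$, the reduction has the form $Y^2=X^3+eX$. It is supersingular when $\ell\equiv3\pmod4$, and otherwise its Frobenius is an element of $\mathbb Z[i]$ of norm $\ell$. If $\ell\mid y$, the reduction has the form $Y^2=X^3+e$, which is supersingular when $\ell\equiv2\pmod3$. ∎

## 3. Local solubility

Fix the modulus $M$ of Theorem A. A *modification* of $(A,B,C)$ is a triple $(Aa,Bb,Cc)$, where $a,b,c$ are pairwise coprime positive integers, prime to $ABC$ and congruent to $1$ modulo $M$. A modification of a modification is again a modification.

Let $\Sigma$ be the set of primes that divide $ABC$ or are at most $(pqr)^2$. Choose a positive integer $N=N(A,B,C)$ with two properties:

- it is divisible by $Mpqr$ and by every prime in $\Sigma$;
- every integer congruent to $1$ modulo $N$ is a $(pqr)$th power in $\mathbb Z_\ell^\times$ for all $\ell\in\Sigma$.

**Lemma 3.1.** *Let $(A,B,C)$ be locally soluble, and let $a\equiv1\pmod N$ be positive. Suppose that $-C/B$ is a $\gcd(q,r)$th power modulo each prime factor of $a$. Then $(Aa,B,C)$ is a locally soluble modification. The corresponding statements hold for the other two coefficients.*

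*Proof.* Over $\mathbb R$, and over $\mathbb Z_\ell$ for $\ell\in\Sigma$, the factor $a$ can be absorbed into $x^p$.

If $\ell\mid a$, then $\ell\notin\Sigma$. Write $g=\gcd(q,r)=qi-rj$. By Hensel's lemma, $-C/B=w^g$ for some $w\in\mathbb Z_\ell^\times$. Then $(0,w^i,w^j)$ is a primitive solution.

Every remaining prime satisfies $\ell\nmid aABC$ and $\ell>(pqr)^2$. By (2.2), the new equation has a nonzero solution modulo $\ell$. This solution is nonsingular, so it lifts to $\mathbb Z_\ell$. ∎

**Definition 3.2.** A triple $(A,B,C)$ is *marked* if there are primes $\lambda_A\mid A$, $\lambda_B\mid B$ and $\lambda_C\mid C$, each dividing $ABC$ exactly once and none dividing $6pqr$.

**Lemma 3.3.** *Every locally soluble triple has a marked, locally soluble modification $(A\lambda_A,B\lambda_B,C\lambda_C)$, with the three primes arbitrarily large. Any primitive solution for a marked triple satisfies*
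$$\lambda_A\nmid yz,\qquad\lambda_B\nmid xz,\qquad\lambda_C\nmid xy.$$
*In particular, $xyz\ne0$.*

*Proof.* Apply Lemma 3.1 with $a$ a large prime that splits completely in $\mathbb Q(\mu_N,\sqrt[q]{-C/B})$. Then treat the other two coefficients in the same way, updating $N$ each time.

Now let $(A,B,C)$ be marked. If $\lambda_A$ divides one of $y,z$, then (1.1) shows that it divides both. Hence $\lambda_A^2\mid Ax^p$, so $\lambda_A\mid x$, contrary to primitivity. The other assertions are symmetric. ∎

## 4. Descent for global points

Throughout this section, $p<r$ and $(A,B,C)$ is marked and locally soluble.

### 4.1. Admissible primes

**Definition 4.1.** A prime $\ell\nmid N$ is *admissible* if

1. $-C/B$ is a $\gcd(q,r)$th power modulo $\ell$; and
2. in the case $p=q$, the number $-A/B$ is not a $p$th power modulo $\ell$.

An *obstructing family* is a finite collection of infinite sets $\mathcal P_1,\dots,\mathcal P_h$ of admissible primes with the following property. For every primitive solution $(x,y,z)$ of (1.1), there is an $i$ such that no prime of $\mathcal P_i$ divides $x$.

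**Proposition 4.2.** *If an obstructing family exists, then some modification of $(A,B,C)$ is a counterexample.*

*Proof.* From each $\mathcal P_i$, choose $\varphi(N)$ primes in a single residue class modulo $N$, with all the chosen primes distinct. Their product $a$ is squarefree and congruent to $1$ modulo $N$. By Lemma 3.1, $(Aa^p,B,C)$ is a locally soluble modification.

Suppose it has a primitive solution $(x,y,z)$. Then $(ax,y,z)$ solves (1.1), and $ax$ has a prime factor in every $\mathcal P_i$. This solution therefore cannot be primitive. So some prime $\ell\mid a$ divides $y$ and $z$ but not $x$. Dividing the equation by $\ell^p$ and using $r>p$ gives
$$A(ax/\ell)^p+B\ell^{\,q-p}(y/\ell)^q\equiv0\pmod\ell.$$
The first term is a unit. This is impossible if $p<q$, and contradicts admissibility if $p=q$. ∎

We now construct an obstructing family in every signature with $p<r$. In doing so we tacitly discard the primes dividing $N$.

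### 4.2. Hyperbolic signatures

**Proposition 4.3.** *In hyperbolic signature, an obstructing family exists.*

*Proof.* A prime that splits completely in $F_0=\mathbb Q(\mu_q,\sqrt[q]{-C/B})$ satisfies condition (1) of Definition 4.1. The prime $\lambda_A$ is unramified in $F_0$ and ramified in $F=F_0(\sqrt[q]{-A/B})$, so $F\ne F_0$. Hence infinitely many primes split completely in $F_0$ but not in $F$, and these are admissible.

By Theorem 2.1 and Lemma 3.3, there are finitely many primitive solutions, all with $x\ne0$. Take $\mathcal P_1$ to be the set of admissible primes dividing none of these values of $x$. ∎

### 4.3. Descent over a quadratic field

In signature $(2,2,r)$, the next argument expresses a class group obstruction for a non-maximal quadratic order in terms of residue symbols. Such obstructions originate in [DG, §8], and are developed for non-maximal orders and odd $r$ in [DKKRSW].

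**Proposition 4.4.** *An obstructing family exists in the signatures $(2,2,r)$ with $r\ge3$, and in signature $(2,4,4)$.*

*Proof.* The field $K=\mathbb Q(\sqrt{-AB})$ is quadratic, ramified at $\lambda_A$ and unramified at $\lambda_C$. For a primitive solution, put
$$\alpha=Ax+y^{q/2}\sqrt{-AB},\qquad\text{so that}\qquad\alpha\bar\alpha=-ACz^r.$$
A prime of $K$ not dividing $2ABC$ cannot divide both $\alpha$ and $\bar\alpha$, since it would then divide $x$, $y$ and $z$. The valuation of $\alpha$ at any such prime is therefore divisible by $r$. By (F2), the elements $\alpha$ lie in finitely many classes modulo $K^{\times r}$. It suffices to construct one set $\mathcal P$ for each class.

Fix a solution $(x_0,y_0,z_0)$ with associated element $\alpha_0$, and put $\beta=-\alpha_0/\bar\alpha_0$. Since $\lambda_C\nmid2Ax_0$, no prime above $\lambda_C$ divides both $\alpha_0$ and $\bar\alpha_0$. Thus $\beta$ has valuation $\pm1$ modulo $r$ at the primes above $\lambda_C$. Set
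$$F_0=K\big(\mu_r,\sqrt{-BC}\big),\qquad F=F_0(\gamma),\qquad\gamma^r=\beta.$$
Both fields are Galois over $\mathbb Q$, because $\bar\beta=\beta^{-1}$. The ramification index of $\lambda_C$ is $2$ in $F_0$ and is divisible by $r\ge3$ in $F$. Hence $F\ne F_0$.

Ramification at $\lambda_C$ shows that $\sqrt{-BC}\notin\mathbb Q(\mu_r)$. Ramification at $\lambda_A$ shows that $K\not\subset\mathbb Q(\mu_r,\sqrt{-BC})$. So some automorphism of $F_0$ inverts $\mu_r$, fixes $\sqrt{-BC}$ and is nontrivial on $K$. For each extension $g$ of it to $F$, the element $\zeta=\gamma\,g(\gamma)$ is an $r$th root of unity. Distinct extensions give distinct values of $\zeta$, so we may choose $g$ with $\zeta\ne1$.

Let $\mathcal P$ be the set of primes $\ell\nmid z_0$, unramified in $F$, whose Frobenius class contains $g$. Such a prime is inert in $K$, satisfies $\ell\equiv-1\pmod r$, and has $-BC$ as a quadratic residue. It is admissible; in signature $(2,4,4)$ this uses that squares modulo $\ell\equiv3\pmod4$ are fourth powers. Modulo a suitable prime above $\ell$,
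$$\beta^{(\ell+1)/r}=\gamma^{\ell+1}\equiv\zeta\not\equiv1.\tag{4.1}$$

Suppose that a primitive solution has $\alpha=\alpha_0\eta^r$ with $\eta\in K^\times$, and that some $\ell\in\mathcal P$ divides $x$. Then $\ell\nmid y$, so $\alpha$ and $\eta$ are units at $\ell$, and $\bar\alpha\equiv-\alpha$. As $\bar\eta\equiv\eta^\ell$, we obtain
$$1\equiv-\alpha/\bar\alpha=\beta(\eta/\bar\eta)^r\equiv\beta\,\eta^{-r(\ell-1)}\pmod{\ell}.$$
Therefore $\beta^{(\ell+1)/r}\equiv\eta^{\ell^2-1}\equiv1$, contradicting (4.1). ∎

### 4.4. Descent using Frey curves

**Proposition 4.5.** *An obstructing family exists in the signatures $(2,3,r)$ with $3\le r\le6$.*

*Proof.* Every prime $\ell\equiv2\pmod3$ is admissible. Take $k=2$ if $r$ is even and $k=r$ otherwise. By Lemma 2.2, it suffices to construct a set $\mathcal P$ for each representation $\rho$ that occurs.

Suppose $k=2$. The cubic defining $E$ is Eisenstein at $\lambda_B$, since $\lambda_B\nmid x$. Thus the image of $\rho$ contains an element of order $3$, which has trace $1$. The only quadratic subfield of $\mathbb Q(E[2])$ is $\mathbb Q(\sqrt\Delta)=\mathbb Q(\sqrt{3AC})$. It ramifies at $\lambda_A$, so it differs from $\mathbb Q(\sqrt{-3})$. Hence infinitely many primes $\ell\equiv2\pmod3$ have $t_\ell=1$. By Lemma 2.2(a) and (b), none of them divides $x$.

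Suppose $k=r\in\{3,5\}$. At $\lambda_C$ the reduction is multiplicative and $v_{\lambda_C}(\Delta)\equiv1\pmod k$. By the theory of the Tate curve, the image of $\rho$ contains an element of order $k$. We consider the two cases in (F3).

If the image contains $\mathrm{SL}_2(\mathbb F_k)$, it equals $\mathrm{GL}_2(\mathbb F_k)$, whose commutator subgroup is $\mathrm{SL}_2(\mathbb F_k)$. Multiplying complex conjugation by a suitable product of commutators gives a Galois element that inverts $\mu_{12}$ and has image $\left(\begin{smallmatrix}0&1\\1&1\end{smallmatrix}\right)$. So infinitely many primes $\ell\equiv11\pmod{12}$ have $t_\ell\ne0$. By Lemma 2.2(a), none of them divides $x$.

Otherwise the image lies in a Borel subgroup, so $\rho(\mathrm{Frob}_\ell)$ has eigenvalues in $\mathbb F_k$ with product $\ell$.

- For $k=3$, take the primes $\ell\equiv5\pmod{12}$. The eigenvalues are $1$ and $-1$, so $t_\ell=0$. Since $u^2+v^2\equiv2\pmod3$ forces $3\nmid u$, Lemma 2.2(b) gives $\ell\nmid x$.
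- For $k=5$, take the primes $\ell\equiv47\pmod{60}$. Since $-\ell$ is not a square modulo $5$, we have $t_\ell\ne0$. Lemma 2.2(a) gives $\ell\nmid x$. ∎

## 5. Main theorems

### 5.1. Equal exponents

Let $p=q=r=n\ge3$, and let $(A,B,C)$ be marked and locally soluble. Choose a divisor $m$ of $n$ that is either an odd prime or $4$. Let $s$ be the prime dividing $m$, and let $S$ be the set of primes dividing $nABC$.

The field $\mathbb Q(\sqrt{-AC})$ ramifies at $\lambda_A\nmid n$. Hence infinitely many primes $\ell\equiv-1\pmod n$ have $-AC$ as a quadratic residue. For these primes $\gcd(n,\ell-1)\le2$, so $-C/A$ is an $n$th power modulo $\ell$.

Choose distinct such primes $\ell_1,\dots,\ell_t$ in one invertible residue class modulo $N$, with $t$ a positive multiple of $\varphi(N)$. Put $d=\ell_1\cdots\ell_t$. By Lemma 3.1, $(A,Bd,C)$ is a locally soluble modification. Write $N'=N(A,Bd,C)$, and set
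$$\theta^m=-Bd/A,\qquad K=\mathbb Q(\theta),\qquad L=\mathbb Q\big(\mu_{N'},\sqrt[n]{-Bd/A}\big).$$
The field $K$ has degree $m$ and is totally ramified at each $\ell_i$. It is unramified at every other prime outside $S$. The field $L$ is Galois over $\mathbb Q$ and contains $K$.

Let $\Gamma$ be the quotient of $\mathrm{Cl}(K)/m\,\mathrm{Cl}(K)$ by the classes of the primes above $S$. Let $H/K$ be the corresponding unramified abelian extension.

**Lemma 5.1.** *If $t$ is sufficiently large in terms of $n$ and $S$, then $H\not\subset L$.*

*Proof.* Write $\ell_i\mathcal O_K=\mathfrak l_i^m$, and let $W$ be the kernel of
$$(\mathbb Z/m\mathbb Z)^t\longrightarrow\mathrm{Cl}(K)[m],\qquad(e_i)\longmapsto\Big[\prod\mathfrak l_i^{e_i}\Big].$$
If $\prod\mathfrak l_i^{e_i}=(\gamma)$, then $\gamma^m/\prod\ell_i^{e_i}$ is a unit. This defines a homomorphism $W\to\mathcal O_K^\times/\mathcal O_K^{\times m}$, whose target has order at most $m^m$.

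For $(e_i)$ in the kernel of this homomorphism, $\prod\ell_i^{e_i}$ is an $m$th power in $K$. By Kummer theory, it is a power of $-Bd/A$ times an $m$th power in $\mathbb Q(\mu_m)$. Comparing valuations above the $\ell_i$, which are unramified in $\mathbb Q(\mu_m)$, shows that all the $e_i$ are equal. Thus $|W|\le m^{m+1}$.

There are at most $m|S|$ primes above $S$, and $|\mathrm{Cl}(K)/m\,\mathrm{Cl}(K)|=|\mathrm{Cl}(K)[m]|$. Consequently
$$[H:K]=|\Gamma|\ge m^{\,t-m-1-m|S|}.\tag{5.1}$$

Now put $H_0=H\cap K(\mu_{N'})$, and regard $\mathrm{Gal}(K(\mu_{N'})/K)$ as a subgroup of $(\mathbb Z/N'\mathbb Z)^\times$. By norm compatibility in class field theory, its inertia subgroups at the finite primes generate the image of
$$\prod_\ell \mathrm{Nm}_{K/\mathbb Q}\big((\mathcal O_K\otimes\mathbb Z_\ell)^\times\big).$$
The factor at $\ell$ always contains $\mathbb Z_\ell^{\times m}$, and equals $\mathbb Z_\ell^\times$ if $\ell$ is unramified in $K$. Since $H_0/K$ is unramified,
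$$[H_0:K]\le\prod_{\ell\in S}[\mathbb Z_\ell^\times:\mathbb Z_\ell^{\times m}]\ \prod_{i=1}^t\gcd(m,\ell_i-1)\le(2m)^{|S|}\,2^t.$$
If $H\subset L$, then $[H:H_0]\le[L:K(\mu_{N'})]\le n$, so $[H:K]\le n(2m)^{|S|}2^t$. As $m\ge3$, this contradicts (5.1) for large $t$. ∎

**Proposition 5.2.** *For $t$ as in Lemma 5.1, there are infinitely many primes $c$ such that $(A,Bd,Cc)$ is a modification of $(A,B,C)$ and a counterexample.*

*Proof.* Let $\Omega$ be the compositum of $L$ and all conjugates of $H$, and put $G=\mathrm{Gal}(\Omega/\mathbb Q)$. Since $L$ contains every conjugate of $K$, the normal subgroup $\mathrm{Gal}(\Omega/L)$ is an $s$-group. It is nontrivial by Lemma 5.1. Let $P$ be a Sylow $s$-subgroup of $G$. Then $\mathrm{Gal}(\Omega/L)$ is a nontrivial normal subgroup of $P$, so it contains an element $g\ne1$ of the centre of $P$.

We claim that every conjugate of $g$ acts nontrivially on $H$. The subgroups $\mathrm{Gal}(\Omega/K)$ and $P$ have coprime indices, so $G=\mathrm{Gal}(\Omega/K)\,P$. Every conjugate of $g$ is therefore of the form $\kappa g\kappa^{-1}$ with $\kappa\in\mathrm{Gal}(\Omega/K)$. As $H/K$ is abelian, all these conjugates have the same restriction to $H$. If it were trivial, then $g$ would fix $L$ and every conjugate of $H$, forcing $g=1$. This proves the claim.

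Let $c$ be a prime, unramified in $\Omega$, whose Frobenius class contains $g$. It splits completely in $L$, so $(A,Bd,Cc)$ is a locally soluble modification by Lemma 3.1. By the claim, every prime of $K$ above $c$ has nontrivial class in $\Gamma$.

Suppose $(x,y,z)$ is a primitive solution for this triple. Put $X=x^{n/m}$, $Y=y^{n/m}$ and $\alpha=X-Y\theta$. Then
$$\mathrm{Nm}_{K/\mathbb Q}(\alpha)=-Ccz^n/A\ne0.$$
Let $\ell\notin S$ be a prime dividing $cz$. We have $\ell\nmid d$, since otherwise $\ell$ would divide $z$, $x$ and $y$ in turn. We also have $\ell\nmid y$, since otherwise it would divide $x$ and then $z$.

The minimal polynomial of $\theta$ is separable modulo $\ell$. Hence exactly one prime above $\ell$ divides $\alpha$, namely the prime of degree one at which $\theta\equiv X/Y$. Its exponent in $\alpha$ is $v_\ell(cz^n)$. Since $\alpha$ is integral outside $S$, we obtain
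$$\alpha\mathcal O_K=\mathfrak c\,\mathfrak z^n\,\mathfrak s,$$
where $\mathfrak c$ is a prime above $c$ and $\mathfrak s$ is a fractional ideal supported above $S$. Thus $\mathfrak c$ is trivial in $\Gamma$, a contradiction. ∎

### 5.2. Proofs of Theorems A and B

*Proof of Theorem A.* By Lemma 3.3, we may replace $(A,B,C)$ by a marked, locally soluble modification. If $p=r$, then $p\ge3$ and Proposition 5.2 applies. If $p<r$, the list (2.1) shows that one of Propositions 4.3, 4.4 and 4.5 provides an obstructing family, and Proposition 4.2 applies. In either case, some modification of the original triple is a counterexample. There are infinitely many, because the marking primes can be arbitrarily large. ∎

*Proof of Theorem B.* The Hasse–Minkowski theorem gives (4) ⇒ (1). The triple $(1,1,-1)$ is locally soluble in every signature, since it has the solution $(1,0,1)$. Thus (1) implies both (2) and (3). If (4) fails, Theorem A shows that (3) fails. Applied to $(1,1,-1)$, it also shows that (2) fails. ∎

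**Remark 5.3.** Start from $(1,1,-1)$ in signature $(n,n,n)$, with $n\ge3$. The counterexamples obtained have $ABC$ squarefree, and $C/A$ runs through infinitely many classes modulo $n$th powers. For $n\ge4$ the Fermat curve has a finite automorphism group, so only finitely many diagonal twisting classes give any one curve over $\mathbb Q$. There are therefore infinitely many pairwise non-isomorphic Fermat curves of each degree $n\ge4$ that violate the Hasse principle.

## 6. Statistics

Let $p<q<r$ be pairwise coprime and let $(A,B,C)$ be locally soluble. In this section the triple need not be marked. Implied constants may depend on it and on the signature.

**Lemma 6.1.** *Every triple $(Aa^p,Bb^q,Cc^r)\in\mathcal F(T)$ is locally soluble. If $(x,y,z)$ is a primitive solution for it, then $(ax,by,cz)$ is a primitive solution of (1.1).*

*Proof.* Over $\mathbb R$, and over $\mathbb Z_\ell$ for $\ell\nmid abc$, the new equation is equivalent to (1.1). If $\ell\mid a$, then $w=-Cc^r/(Bb^q)$ is a unit at $\ell$. Writing $1=qi-rj$ gives the primitive solution $(0,w^i,w^j)$. The primes dividing $b$ or $c$ are handled in the same way.

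Suppose a prime $\ell$ divides $ax$, $by$ and $cz$. It divides exactly one of $a,b,c$; let $e$ be the corresponding exponent. By primitivity of $(x,y,z)$, the corresponding term of the equation has valuation exactly $e$.

The valuations of the other two terms are positive multiples of their exponents, or infinite, so neither equals $e$. They must therefore be equal to each other and smaller than $e$. Thus $e$ exceeds the product of the other two exponents. This forces $e=r>pq$, in which case $c=1$, a contradiction. ∎

*Proof of Theorem C.* By Lemma 6.1, every member of $\mathcal F(T)$ is locally soluble. Each soluble member gives a primitive solution $(x,y,z)$ of (1.1) with $a\mid x$, $b\mid y$ and $c\mid z$.

If the signature is not $(2,3,5)$, it is hyperbolic. There are then finitely many such solutions, and none has $x=y=0$. So $a$ or $b$ is bounded, which holds for a proportion $O(T^{-1/q})$ of $\mathcal F(T)$.

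Now take signature $(2,3,5)$. If $z=0$, then $y^3\mid A$, so $b=1$. This accounts for a proportion $O(T^{-1/3})$. Otherwise, apply Lemma 2.2 with $k=5$, and fix one of the finitely many representations $\rho$.

The primes $\ell\nmid30ABC$ with $\ell\not\equiv1\pmod{12}$ and $\ell\not\equiv-1\pmod5$ have density $9/16$. Partition them into
$$\begin{aligned}
\mathcal P_x&=\{\ell:\ t_\ell\ne0,\ \ell\equiv3\ (\mathrm{mod}\ 4)\},\\
\mathcal P_y&=\{\ell:\ t_\ell\ne0,\ \ell\equiv5\ (\mathrm{mod}\ 12)\},\\
\mathcal P_z&=\{\ell:\ t_\ell=0\}.
\end{aligned}$$
These sets are defined by Frobenius conditions, and their densities satisfy $\delta_x+\delta_y+\delta_z=9/16$. By Lemma 2.2(a), (c) and (d), the integers $a$, $b$ and $c$ have no prime factors in $\mathcal P_x$, $\mathcal P_y$ and $\mathcal P_z$, respectively. By (F4), the number of possible triples is
$$\ll\frac{T^{1/2}}{(\log T)^{\delta_x}}\cdot\frac{T^{1/3}}{(\log T)^{\delta_y}}\cdot\frac{T^{1/5}}{(\log T)^{\delta_z}}=\frac{T^{31/30}}{(\log T)^{9/16}}.$$
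Summing over $\rho$ and using $|\mathcal F(T)|\asymp T^{31/30}$ completes the proof. ∎

## References

- **[Dah]** S. R. Dahmen, *On the Diophantine equation $ax^2+by^3=cz^5$*, AMS meeting abstract 1041-11-217 (2008).
- **[DG]** H. Darmon and A. Granville, *On the equations $z^m=F(x,y)$ and $Ax^p+By^q=Cz^r$*, Bull. London Math. Soc. 27 (1995), 513–543.
- **[DKKRSW]** J. Duque-Rosero, C. Keyes, A. Kobin, M. Roy, S. Sankar and Y. Wang, *The integral Hasse principle for stacky curves associated to a family of generalized Fermat equations*, arXiv:2509.13248.
- **[DM]** R. Dietmann and O. Marmon, *Random Thue and Fermat equations*, Acta Arith. 167 (2015).
- **[KK]** C. Keyes and A. Kobin, *On $p$-adic solubility of $Ax^\ell+By^m+Cz^n=0$*, with an appendix by S. Arango-Piñeros, C. Keyes and A. Kobin, arXiv:2608.18525.
- **[Kra]** A. Kraus, *Contre-exemples au principe de Hasse pour les courbes de Fermat*, Acta Arith. 174 (2016).
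- **[Min]** Kh. P. Minchev, *Strong approximation for varieties over an algebraic number field*, Dokl. Akad. Nauk BSSR 33 (1989).
- **[PSS]** B. Poonen, E. F. Schaefer and M. Stoll, *Twists of $X(7)$ and primitive solutions to $x^2+y^3=z^7$*, Duke Math. J. 137 (2007).
- **[RZ]** P. Roquette and H. Zassenhaus, *A class rank estimate for algebraic number fields*, J. London Math. Soc. 44 (1969).
- **[Ser1]** J.-P. Serre, *Propriétés galoisiennes des points d'ordre fini des courbes elliptiques*, Invent. Math. 15 (1972).
- **[Ser2]** J.-P. Serre, *Divisibilité de certaines fonctions arithmétiques*, Enseign. Math. 22 (1976).
- **[Sil]** J. H. Silverman, *Advanced Topics in the Arithmetic of Elliptic Curves*, Springer, 1994.
- **[Wei]** A. Weil, *Numbers of solutions of equations in finite fields*, Bull. Amer. Math. Soc. 55 (1949).
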